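\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sW}{\mathcal{W}}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\PO}{PO}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ein}{in}
\DeclareMathOperator{\eout}{out}

\begin{document}

\title[Fibered manifolds and convex cocompactness]{Fibered manifolds with $\Hyp^{p,q}$--convex cocompact fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed aspherical $p$--manifold whose fundamental group is convex cocompact in the pseudo-Riemannian hyperbolic space $\Hyp^{p,q}$ has a higher analogue of Teichm\"uller space. For large $p$ the known examples all derive from real hyperbolic manifolds. In this article we construct examples in every dimension by an induction that starts from the circle and uses no hyperbolic lattices. They are ramified covers of tori, and for odd $p$ they fiber over the circle. The representations are obtained by bending a flat torus according to the geometry of the right-angled octagon.
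\end{abstract}

\maketitle

\section{Introduction}

Let $\Hyp^{p,q}$ be the space of negative lines of a real quadratic form of signature $(p,q+1)$, so that $\Hyp^{p,0}$ is real hyperbolic space. Danciger--Gu\'eritaud--Kassel extended the notion of convex cocompactness from Kleinian groups to subgroups of $\PO(p,q+1)$ \cite{DGK}. It behaves especially well for the fundamental group $\Gamma$ of a closed aspherical $p$--manifold. In that case Beyrer--Kassel proved that the convex cocompact representations fill entire connected components of $\Hom\bigl(\Gamma,\PO(p,q+1)\bigr)$, which they call higher higher Teichm\"uller spaces \cite{BK}.

However, few groups are known to have such representations. The basic examples are the groups of closed real hyperbolic manifolds. Lee--Marquis found further examples among Coxeter groups in dimensions $4$ through $8$ \cite{LM}, but Coxeter groups cannot supply examples of large dimension \cite{JS}. Monclair--Schlenker--Tholozan showed that Gromov--Thurston manifolds, which are assembled from pieces of hyperbolic manifolds, give examples in all dimensions $p\ge4$ \cite{MST}. To our knowledge every known example of large dimension is made in some such way from real hyperbolic manifolds, and thus ultimately from arithmetic lattices.

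As a result, little is known about the possible topology of these manifolds. For instance, closed hyperbolic $3$--manifolds virtually fiber over the circle \cite{Agol}, and Italiano--Martelli--Migliorini found a fibered cusped hyperbolic $5$--manifold \cite{IMM}. We know of no fibered example of large dimension, whether for $q=0$ or for any other $q$. We are led to the following question.

\begin{quest}
\label{quest:Main}
Can closed $p$--manifolds with $\Hyp^{p,q}$--convex cocompact fundamental group be constructed in all dimensions without starting from real hyperbolic manifolds? When $p$ is odd, can such a manifold fiber over the circle?
\end{quest}

We answer both parts affirmatively.

\begin{thm}
\label{thm:Main}
For each $p\ge2$ there are a closed smooth $p$--manifold $X$ and an integer $q\ge1$ with the following properties.
\begin{enumerate}
\item There is a faithful representation $\rho\colon\pi_1X\to\PO(p,q+1)$ with $\Hyp^{p,q}$--convex cocompact image. In particular $\pi_1X$ is word hyperbolic.
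\item $X$ is homeomorphic to a nonpositively curved cube complex.
\item If $p$ is odd, then $X$ fibers smoothly over the circle.
\end{enumerate}
\end{thm}

The manifold $X$ is a ramified cover of the $p$--torus. Proposition~\ref{prop:Bending} shows that any such cover with a suitable marking, hyperbolic or not, has a fundamental group acting cocompactly on a spacelike $p$--manifold in some $\Hyp^{p,q}$. Proposition~\ref{prop:Raise} produces marked covers with hyperbolic fundamental group, one dimension at a time. Its proof depends on Agol's theorem \cite{Agol} and on the Lov\'asz Local Lemma. A criterion of Beyrer--Kassel then gives convex cocompactness, and their closedness theorem gives the following corollary.

\begin{cor}
\label{cor:Teich}
For each odd $p\ge3$ there are a closed fibered $p$--manifold $X$ and an integer $q\ge 1$ such that some connected component of $\Hom\bigl(\pi_1X,\PO(p,q+1)\bigr)$ consists entirely of faithful $\Hyp^{p,q}$--convex cocompact representations.
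\end{cor}

\subsection{Related Problems and Open Questions}

Ramified covers of tori were proposed as a source of hyperbolic groups by Gromov \cite{Gromov}. Bestvina observed that Gromov's $5$--dimensional example is not hyperbolic; see Brady \cite{Brady}, who developed the method in dimension three. Here the ramification is allowed to vary from sheet to sheet, and this freedom is what eliminates the flats. The inductive step glues together thickened books, in the manner of Thurston's books of $I$--bundles.

Bending goes back to Thurston and Johnson--Millson \cite{JM}. The idea of absorbing a large cone angle by bending in a timelike direction is taken from \cite{MST}. The object that we bend is not hyperbolic space but a flat product of hyperbolas, the higher-dimensional form of the surfaces studied by Barbot \cite{Barbot}.

Theorem~\ref{thm:Main} does not settle the Riemannian fibering problem, since our $q$ is positive and indeed very large.

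\begin{quest}
Can one take $q=1$ in Theorem~\ref{thm:Main}? Do the manifolds $X$ admit Riemannian metrics of negative curvature?
\end{quest}

Although the construction uses no hyperbolic lattices, we do not prove that none appear in its output. Nor do we prove that our groups are not commensurable with Gromov--Thurston groups, which are not known to virtually fiber in large dimensions.

\begin{quest}
Is there a constant $k$, independent of $p$, such that $X$ can be chosen so that $\pi_1X$ contains no uniform lattice of $\PO(n,1)$ with $n\ge k$?
\end{quest}

\section{Routes in labeled graphs}
\label{sec:Graphs}

The main result of this section is Proposition~\ref{prop:Labeling}, which provides the pattern along which books will be glued in Section~\ref{sec:Proof}.

\begin{defn}[Switching graphs]
A \emph{switching graph} is a finite connected directed graph $\sG$ in which each vertex $v$ has exactly two incoming edges $\ein_i(v)$ and two outgoing edges $\eout_i(v)$, indexed by $i\in\Z/2$. At $v$, the edge $\ein_i(v)$ is \emph{$(+)$--matched} with $\eout_i(v)$ and \emph{$(-)$--matched} with $\eout_{i+1}(v)$. Both relations are understood to be symmetric. A \emph{route} of length $\ell$ is a nonbacktracking path $e_0,v_1,e_1,\dots,v_\ell,e_\ell$, whose edges may be traversed in either direction.
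\end{defn}

\begin{defn}[Rules]
Let $S$ be a finite set. A \emph{rule} assigns to each element of $S$ one of the four values \emph{stop}, \emph{branch}, $+$, $-$. It is \emph{subcritical} if the number of stop elements exceeds twice the number of branch elements.

Suppose each vertex $v$ of $\sG$ has a label $s(v)\in S$. A route \emph{obeys} the rule if no $s(v_j)$ has value stop, and if $e_{j-1}$ and $e_j$ are $(\pm)$--matched at $v_j$ whenever $s(v_j)$ has value $\pm$.
\end{defn}

\begin{prop}
\label{prop:Labeling}
For each finite set $S$ with at least two elements, there are an integer $\ell$ and an $S$--labeled switching graph in which no route of length $\ell$ obeys a subcritical rule.
\end{prop}

\begin{proof}
Let $m=|S|$ and $\sigma=1-1/m$. Choose $\epsilon>0$ with $\sigma e^\epsilon<1$, and then choose $\ell\ge 2$ so large that
\[
   4^{m+1}\ell\,(\sigma e^\epsilon)^\ell\le \min\{\epsilon/2,\,1/2\}.
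\]
Let $\sG$ be a switching graph of girth greater than $\ell$, for instance the Cayley graph of a suitable finite quotient of the free group of rank two. The $\ell$ vertices of a route of length $\ell$ are then distinct. Label the vertices independently and uniformly at random. For each subcritical rule and each route of length $\ell$, consider the event that the route obeys the rule.

Fix a subcritical rule with $a$ stop elements and $b$ branch elements, and fix an edge by which a route arrives at a vertex. Summed over the three possible exits, the probability that the rule is obeyed at this vertex is
\[
   \frac{3b+(m-a-b)}{m}\le\sigma .
\]
The same estimate holds for routes read backwards. A route through a given vertex $v$ is specified by the position of $v$ in it, the edge entering $v$, and its successive extensions forwards and backwards. There are at most $4^m$ rules. Hence the events whose routes pass through $v$ have probabilities summing to at most $4^m\cdot4\ell\sigma^\ell$.

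For each event $A$, put $x_A=e^{\epsilon\ell}\Pr(A)$, so that $x_A\le1/2$. Write $B\sim A$ if the routes of $A$ and $B$ have a vertex $v_j$ in common. Then $A$ is independent of the collection of all events with $B\not\sim A$, and $\sum_{B\sim A}x_B\le\epsilon\ell/2$. Therefore
\[
   x_A\prod_{B\sim A}(1-x_B)\ \ge\ x_A\exp\Bigl(-2\sum_{B\sim A}x_B\Bigr)\ \ge\ \Pr(A).
\]
This inequality is the hypothesis of the general Lov\'asz Local Lemma \cite[Ch.~5]{AS}. Thus with positive probability none of the events occurs.
\end{proof}

\section{Ramified tori and spacelike graphs}
\label{sec:Tori}

Give the torus $T^p=(\R/\Z)^p$ its cube structure with one vertex.

\begin{defn}[Ramified tori]
\label{defn:Ramified}
A \emph{ramified $p$--torus} is a compact connected cube complex $X$ with a map $h\colon X\to T^p$ that takes open cubes isometrically onto open cubes and has the following local form. Near each vertex, $h$ is a product of \emph{factors} of two kinds:
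\begin{enumerate}
\item a \emph{line}, which is the identity map of an interval in one coordinate;
\item a \emph{cone}, which is the double cover of a disc in two of the coordinates, ramified at its center.
\end{enumerate}
\end{defn}

Each vertex link is a join of $0$--spheres and octagons. Thus $X$ is a closed $p$--manifold, and it is nonpositively curved by Gromov's link condition. The map $h$ identifies each $p$--cube with $[0,1]^p$, and gives each edge a direction $i\in\{1,\dots,p\}$ and an orientation.

\begin{defn}[Markings]
A \emph{facet} of $X$ is a $(p-1)$--cube. At each of its vertices a facet has positive codimension in exactly one factor, and we say that it \emph{belongs} to that factor. A \emph{marking} is a function from the set of facets to a finite set of \emph{marks} such that, at each vertex, two facets have the same mark if and only if they belong to the same factor.
\end{defn}

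A finite cover of a marked ramified torus is again a marked ramified torus.

\begin{prop}
\label{prop:Fiber}
A ramified $p$--torus $X$ has a natural smooth structure. If $p$ is odd, then $X$ fibers smoothly over the circle.
\end{prop}

\begin{proof}
Near every point, not only near vertices, $h$ is a product of lines and cones. On a line we use the coordinate $t_i$ of the torus. On a cone centered at $(c_i,c_j)$ we use a complex coordinate $z$ with $z^2=(t_i-c_i)+\sqrt{-1}\,(t_j-c_j)$. These charts are smoothly compatible, and $h$ is smooth.

If $p$ is odd, each chart has a line factor. So the map $X\to\R/\Z$ given by the sum of the coordinates of $h$ is a submersion. It is a fiber bundle by Ehresmann's theorem.
\end{proof}

A discrete subgroup of $\PO(p,q+1)$ is \emph{$\Hyp^{p,q}$--convex cocompact} if it acts properly and cocompactly on a closed, properly convex subset of $\Hyp^{p,q}$ that has nonempty interior and whose ideal boundary contains no nontrivial projective segment \cite{DGK}.

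\begin{rem}[Spacelike graphs]
\label{rem:Graphs}
The double cover of $\Hyp^{p,q}$ is the quadric of points $w=(x,y)\in\R^p\times\R^{q+1}$ with $\langle w,w\rangle=|x|^2-|y|^2=-1$. The map $w\mapsto\bigl((x,1)/|y|,\ y/|y|\bigr)$ identifies it with $B^p\times S^q$, where $B^p$ is an open hemisphere of $S^p$. If $d_B$ and $d_S$ are the spherical distances between the two components of $w$ and $w'$, then
\[
   \langle w,w'\rangle=-1+|y|\,|y'|\,(\cos d_B-\cos d_S).
\]
Thus $\langle w,w'\rangle\le-1$ exactly when $d_S\le d_B$. A \emph{weakly spacelike $p$--graph} is the image in $\Hyp^{p,q}$ of the graph of a $1$--Lipschitz map $B^p\to S^q$.
\end{rem}

\begin{thm}[Beyrer--Kassel \cite{BK}]
\label{thm:BK}
Let $p\ge2$ and $q\ge1$.
\begin{enumerate}
\item\label{item:Criterion} A discrete word hyperbolic subgroup of $\PO(p,q+1)$ that acts properly and cocompactly on a weakly spacelike $p$--graph is $\Hyp^{p,q}$--convex cocompact.
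\item\label{item:Closed} If $\Gamma$ is the fundamental group of a closed aspherical $p$--manifold, the representations with finite kernel and $\Hyp^{p,q}$--convex cocompact image form a union of connected components of $\Hom\bigl(\Gamma,\PO(p,q+1)\bigr)$.
\end{enumerate}
\end{thm}

The next proposition is the source of our representations.

\begin{prop}
\label{prop:Bending}
Let $X$ be a ramified $p$--torus with a marking by $k$ marks, and let $q=p+k-1$. Then there is a discrete and faithful representation $\pi_1X\to\PO(p,q+1)$ whose image acts properly and cocompactly on a weakly spacelike $p$--graph.
\end{prop}

\begin{proof}
Our strategy is to place each cube of the universal cover $\widetilde X$ in a copy of a fixed flat submanifold, bending along each facet in a timelike direction determined by its mark. We check that the bends close up around faces of codimension two, and then that the result is a spacelike graph.

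Let $V$ have an orthogonal basis consisting of vectors $a_1,\dots,a_p$, vectors $b_1,\dots,b_p$, and one vector $n_\mu$ for each mark $\mu$. Each $b_i$ has square $1$ and every other basis vector has square $-1$, so $V$ has signature $(p,q+1)$. Define
\[
   \varphi(t)=\sum_{i=1}^p\bigl(\cosh t_i\,a_i+\sinh t_i\,b_i\bigr),\qquad t\in\R^p,
\]
and note that $\langle\varphi(t),\varphi(t)\rangle=-p$. Let $\tau_i$ be the boost in the plane of $a_i$ and $b_i$ that increases $t_i$ by $1$. Let $\theta$ be the side length of the regular right-angled hyperbolic octagon, and let $\beta_{i,\mu}$ be the boost
\[
   n_\mu\mapsto\cosh\theta\,n_\mu+\sinh\theta\,b_i,\qquad
   b_i\mapsto\sinh\theta\,n_\mu+\cosh\theta\,b_i .
\]
Each boost fixes the orthogonal complement of its plane. So $\beta_{i,\mu}$ commutes with $\tau_j$ when $j\ne i$, and with $\beta_{j,\nu}$ when $j\ne i$ and $\nu\ne\mu$.

For $i\ne j$, the boosts $\beta_{i,\mu}$ and $\beta_{j,\mu}$ act on the hyperbolic plane in the span of $n_\mu,b_i,b_j$. They are translations of length $\theta$ along perpendicular axes through $n_\mu$. Let $P$ be the regular right-angled octagon with a vertex at $n_\mu$ and with sides leaving it in the directions $b_i$ and $b_j$. The initial subwords of
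\begin{equation}
\label{eq:Octagon}
   \bigl(\beta_{i,\mu}\,\beta_{j,\mu}\,\beta_{i,\mu}^{-1}\,\beta_{j,\mu}^{-1}\bigr)^2
\end{equation}
carry the frame $(n_\mu,b_i,b_j)$ by parallel transport to the successive vertices of $P$. The last of these frames is the initial one, since $P$ has area $2\pi$. Hence the word \eqref{eq:Octagon} equals the identity.

We now assign an isometry $G_Q$ of $V$ to each $p$--cube $Q$ of $\widetilde X$. Put $G_Q=1$ for one base cube. If a facet with mark $\mu$ is the face $t_i=1$ of $Q$ and the face $t_i=0$ of $Q'$, we require
\begin{equation}
\label{eq:Transition}
   G_{Q'}=G_Q\,\tau_i\,\beta_{i,\mu}.
\end{equation}
Since $\widetilde X$ is a simply connected PL manifold, it suffices to check consistency around each cube of codimension two. Fix a vertex $w$ of such a cube. If $w$ is the corner $\varepsilon\in\{0,1\}^p$ of $Q$, let $G^w_Q=G_Q\,\tau_1^{\varepsilon_1}\cdots\tau_p^{\varepsilon_p}$. For cubes containing $w$, equation \eqref{eq:Transition} becomes
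\begin{equation}
\label{eq:Centered}
   G^w_{Q'}=G^w_Q\,\beta_{i,\mu}.
\end{equation}
There are two cases. If the facets around the given cube belong to two different factors at $w$, there are four of them, and the two factors have different marks. The product of the transitions is then a commutator of commuting boosts. Otherwise there are eight facets, all belonging to one cone, and the product is \eqref{eq:Octagon}. So the $G_Q$ are well defined.

Define $f\colon\widetilde X\to V$ by $f=G_Q\circ\varphi$ on $Q=[0,1]^p$. These definitions agree on common facets, because $\beta_{i,\mu}$ fixes $\varphi(t)$ when $t_i=0$. Deck transformations preserve coordinates and marks, so $f$ is equivariant for the representation $\rho$ determined by $G_{\gamma Q}=\rho(\gamma)G_Q$.

Next we examine $f$ on the star of a vertex $w$. By \eqref{eq:Centered}, the vector $A_i=G^w_Q(a_i)$ is the same for all $Q$ containing $w$. If $e$ is an edge at $w$ of direction $i$, put $u_e=G^w_Q(\pm b_i)$, where $Q$ contains $e$ and the sign is positive when $e$ is oriented away from $w$. This unit vector is also independent of $Q$, and it is orthogonal to all the $A_j$. We claim that
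\begin{equation}
\label{eq:Obtuse}
   \langle u_e,u_{e'}\rangle\le0\qquad\text{whenever }e\ne e'.
\end{equation}
To see this, normalize so that one of the $G^w_Q$ is the identity. Each factor at $w$ determines a subspace, spanned by the vector $n_\mu$ of its mark and the vectors $b_i$ of its directions. These subspaces are mutually orthogonal and are preserved by all the transitions \eqref{eq:Centered}. So edges in different factors have orthogonal vectors. The two edges of a line satisfy $\langle u_e,u_{e'}\rangle=-\cosh\theta$. The vectors of the eight edges of a cone are the outward unit normals to the eight sides of a right-angled octagon. Two of these are orthogonal if the sides are adjacent, and have inner product less than $-1$ otherwise. This proves the claim.

Let $z$ be a point of the cube spanned at $w$ by edges $e_1,\dots,e_p$, where $e_i$ has direction $i$, and let $r_i\in[0,1]$ be its coordinate along $e_i$. Then
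\[
   f(z)=\sum_{i=1}^p\bigl(\cosh r_i\,A_i+\sinh r_i\,u_{e_i}\bigr).
\]
Let $z'$ be another point of the star, with data $e_i'$ and $r_i'$. Put $\delta_i=|r_i-r_i'|$ if $e_i=e_i'$, and $\delta_i=r_i+r_i'$ otherwise. By \eqref{eq:Obtuse},
\[
   \langle f(z),f(z')\rangle\le-\sum_{e_i=e_i'}\cosh(r_i-r_i')-\sum_{e_i\ne e_i'}\cosh r_i\cosh r_i'
   \le-p-\frac14\sum_{i=1}^p\delta_i^2 .
\]
Since $d(z,z')\le\sum\delta_i$, we conclude that
\begin{equation}
\label{eq:Spacelike}
   \bigl\langle f(z)-f(z'),\,f(z)-f(z')\bigr\rangle\ \ge\ \frac{d(z,z')^2}{2p}
\end{equation}
whenever $z$ and $z'$ lie in a common star.

Let $\pi\colon V\to\R^p$ be the orthogonal projection onto the span of the $b_i$. Its kernel is negative definite, so \eqref{eq:Spacelike} gives $|\pi f(z)-\pi f(z')|\ge d(z,z')/\sqrt{2p}$ locally. By invariance of domain, $\pi f$ is a local homeomorphism. After rescaling, it does not decrease the length of any path. As $\widetilde X$ is complete, $\pi f$ is a covering map \cite[Prop.~I.3.28]{BH}, and hence a homeomorphism onto $\R^p$.

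It follows that $f/\sqrt p$ is a proper embedding onto the graph of a continuous map $B^p\to S^q$. This map is locally $1$--Lipschitz by \eqref{eq:Spacelike} and Remark~\ref{rem:Graphs}, and is therefore $1$--Lipschitz because $B^p$ is convex. In particular the graph contains no pair of opposite vectors, so it embeds properly in $\Hyp^{p,q}$. The group $\pi_1X$ acts freely, properly, and cocompactly on its image. Consequently $\rho$ is discrete and faithful as a representation into $\PO(p,q+1)$.
\end{proof}

\section{Proof of the main theorem}
\label{sec:Proof}

It remains to find marked ramified tori with hyperbolic fundamental group. We use the following standard criterion; see Chepoi--Dragan--Estellon--Habib--Vax\`es \cite{CDEHV} and Hagen \cite{Hagen}.

\begin{prop}
\label{prop:Grids}
For a uniformly locally finite $\CAT(0)$ cube complex $Y$, the following are equivalent.
\begin{enumerate}
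\item $Y$ is hyperbolic.
\item For some $K$, there do not exist two families of $K$ hyperplanes such that each member of one family crosses each member of the other.
\item For some $N$, the $N\times N$ square grid does not embed isometrically in the $1$--skeleton of $Y$.
\end{enumerate}
\end{prop}

\begin{prop}
\label{prop:Raise}
If there is a marked ramified $p$--torus with hyperbolic fundamental group, then there is a marked ramified $(p+1)$--torus with hyperbolic fundamental group.
\end{prop}

\begin{proof}
Let $X$ be the given ramified torus. We refer to the hyperplanes of $\widetilde X$ as \emph{walls}. Let $K\ge1$ be the constant for $\widetilde X$ in Proposition~\ref{prop:Grids}(2), and put $n=6K+2p$ and $D=3n$.

\smallskip\noindent
\emph{Step 1: Coloring the walls.}
Wall stabilizers are quasiconvex, so they are separable in $\pi_1X$ by the theorems of Agol \cite{Agol} and Haglund--Wise \cite{HW}. Up to the action of $\pi_1X$, only finitely many pairs of walls are separated by fewer than $D$ walls. Hence $X$ has a finite cover $X_0$ such that any two distinct lifts of one hyperplane of $X_0$ are separated by at least $D$ walls. Let $S$ be the set of hyperplanes of $X_0$, and \emph{color} each wall by its image in $S$. Walls of the same color are in particular disjoint.

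Now replace $X$ by the mod $2$ homology cover of $X_0$. For $s\in S$, let $H_s$ be the union of the hyperplanes of $X$ of color $s$. Every loop in $X$ crosses $H_s$ an even number of times. So $H_s$ divides $X$ into two closed sides $X_s^+$ and $X_s^-$, whose intersection is $H_s$.

Let $\widehat X$ be the cubical subdivision of $X$, rescaled to have unit edges. It is a ramified torus by means of the map $2h$, and each $H_s$ is a subcomplex. A facet of $\widehat X$ lies either in a facet of $X$, whose mark we give it, or in a hyperplane of $X$, whose color we use as a new mark. This is a marking. Indeed, at the center of a cube $c$ of $X$, the directions along $c$ give line factors whose marks are distinct colors, and the remaining factors come from distinct factors at a vertex of $c$.

Let $Z$ be the universal cover of $\widehat X$. Walls are convex subcomplexes of $Z$. Each wall lies between two parallel hyperplanes of $Z$, its \emph{flanks}, and each hyperplane of $Z$ is a flank of one wall. We record the following fact.
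\begin{itemize}
\item[$(*)$] A geodesic edge path of length $n$ in $Z$ crosses both flanks of at least $3K$ walls, and these walls have distinct colors.
\end{itemize}
For if the path crosses just one flank of a wall, then that wall contains an endpoint of the path, and each vertex lies on at most $p$ walls. The colors are distinct because a path joining two walls of the same color has length at least $2D$. In particular $|S|\ge3$.

\smallskip\noindent
\emph{Step 2: The new manifold.}
Let $\sG$ and $\ell$ be given by Proposition~\ref{prop:Labeling}. Take a copy of $\widehat X\times[0,1]$ for each edge $e$ of $\sG$, and write its points as $(x,e,t)$. Form $X'$ by making the following identifications for each vertex $v$, with label $s=s(v)$, and each $i\in\Z/2$:
\begin{align*}
   (x,\ein_i(v),1)&\sim(x,\eout_i(v),0)&&\text{for }x\in X_s^+,\\
   (x,\ein_i(v),1)&\sim(x,\eout_{i+1}(v),0)&&\text{for }x\in X_s^-.
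\end{align*}
The cube complex $X'$ is compact and connected. Map it to $T^{p+1}$ by $(x,e,t)\mapsto\bigl(2h(x),t\bigr)$.

Consider a vertex of $X'$ lying over $x\in\widehat X$ and $v\in\sG$. If $x\notin H_s$, the factors there are those of $x$ together with a new line. If $x\in H_s$, the line transverse to $H_s$ at $x$ combines with the new direction to give eight quadrants, glued cyclically into a cone, and the other factors are unchanged. Thus $X'$ is a ramified torus.

Give each facet $F\times\{e\}\times[0,1]$ the mark of $F$, and give each facet lying over a vertex $v$ the mark $s(v)$. In both of the cases above, the facets belonging to the new factor are exactly those with mark $s$. So $X'$ is marked.

\smallskip\noindent
\emph{Step 3: The universal cover.}
Let $Y$ be the universal cover of $X'$. The projection $X'\to\widehat X$ lifts to a cubical map $\kappa\colon Y\to Z$. It collapses the edges in the new direction, which we call \emph{rungs}. The hyperplanes dual to rungs are pairwise disjoint. The carrier of each is a convex copy of $Z\times[0,1]$, lying over an edge of $\sG$. We call its two ends \emph{slices}; each is mapped isomorphically onto $Z$ by $\kappa$.

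Deleting the open carriers leaves convex subcomplexes, called \emph{books}. A book lies over a vertex $v$ with label $s$. It is the universal cover of a complex made of two copies of $X_s^+$ and two copies of $X_s^-$, glued along $H_s$. The components of the preimages of these four copies are its \emph{pages}, and the components of the preimage of $H_s$ are its \emph{bindings}. The incidence graph of pages and bindings is a tree. Each binding lies on four pages and in four slices, one slice for each edge of $\sG$ at $v$. These slices contain the four cyclically adjacent pairs of pages. The map $\kappa$ takes each binding onto a wall of color $s$. It takes each page isomorphically onto an \emph{$s$--piece}, meaning the closure of a component of the complement of the walls of color $s$.

Each slice of a book determines a subtree that contains all the bindings of each of its pages. Two distinct slices $A$ and $A'$ share at most one page at any binding. Hence exactly one of the following holds, where $C$ denotes an arbitrary connected subset of the book meeting both $A$ and $A'$.
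\begin{itemize}
\item[(a)] $A$ and $A'$ share a page, and every $C$ meets that page.
\item[(b)] $A$ and $A'$ share a binding but no page, and every $C$ meets that binding.
\item[(c)] $A$ and $A'$ are disjoint, and there are two bindings of one page such that every $C$ meets both of them.
\end{itemize}
In cases (a) and (b), the two slices lie over different edges at $v$.

Suppose now that the $1$--skeleton of $Y$ contains an isometrically embedded $N\times N$ grid with $N=(\ell+1)(3n+1)$. We will obtain a contradiction, so that $Y$ is hyperbolic by Proposition~\ref{prop:Grids}. Each hyperplane dual to a row of the grid crosses each hyperplane dual to a column. Since hyperplanes dual to rungs do not cross each other, we may assume that the rows contain no rungs.

\smallskip\noindent
\emph{Step 4: Grids with few rungs.}
Assume that a column contains at most $\ell$ rungs. Then some $3n\times3n$ subgrid contains no rungs, and so lies in a book.

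A geodesic of length $3n$ in a book meets at most one binding. Otherwise it would contain a path within a page joining two bindings, and $\kappa$ would take this path to one of length at most $D$ joining two walls of the same color. As bindings are convex, the geodesic is a union of at most three subpaths, each lying in a page. So it has a subpath of length $n$ whose image under $\kappa$ is a geodesic.

Apply this to a row and a column of the subgrid. By $(*)$ we obtain two families of $3K$ walls. Each wall of one family crosses each wall of the other, since $\kappa$ takes the squares of the subgrid to squares. This contradicts the choice of $K$.

\smallskip\noindent
\emph{Step 5: Grids with many rungs.}
Assume instead that a column contains more than $\ell$ rungs. Its first $\ell+1$ rungs lie over edges $e_0,\dots,e_\ell$ of $\sG$. Between the rungs over $e_{j-1}$ and $e_j$, the column runs through a book over a vertex $v_j$, from a slice $A_j$ to a different slice $A_j'$.

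Let $\sH$ be the set of hyperplanes of $Y$ dual to the first $n$ edges of a row. Each of them meets all the slices $A_j$ and $A_j'$, and has connected intersection with each of these books. The row passing through an end of the first rung lies in a slice. So $\kappa$ takes the members of $\sH$ into the hyperplanes crossed by a geodesic of length $n$ in $Z$. Let $\sW$ be the set of walls both of whose flanks are crossed by this geodesic. Observe that a wall meeting all flanks of the members of $\sW$ must cross every member of $\sW$.

Define a rule on $S$ as follows.
\begin{itemize}
\item The colors of the walls in $\sW$ have value stop.
\item Any other color $s$ has value branch if some wall of color $s$ crosses every member of $\sW$.
\item For each remaining color $s$, at most one $s$--piece meets all flanks of the members of $\sW$, since a wall of color $s$ separating two such pieces would meet all these flanks too. Give $s$ the value $\pm$ if this piece lies over $X_s^\pm$, and the value $+$ if there is no such piece.
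\end{itemize}
By $(*)$ there are at least $3K$ stop colors. By the choice of $K$ there are fewer than $K$ branch colors. So the rule is subcritical.

Fix $j$, let $s=s(v_j)$, and apply Step~3 to $A_j$ and $A_j'$, with $C$ ranging over the members of $\sH$ intersected with the book.

Case (c) cannot occur. It would give two distinct walls of color $s$, each crossing every member of $\sW$. Then each of the $D\ge K$ or more walls separating these two would also cross every member of $\sW$, contrary to the choice of $K$. Hence $e_{j-1}\ne e_j$.

In case (b), a wall of color $s$ crosses every member of $\sW$. Walls of the same color are disjoint, so $s$ is not a stop color. Therefore it is a branch color.

In case (a), the common page is mapped onto an $s$--piece meeting both flanks of every member of $\sW$. An $s$--piece lies on one side of each wall of color $s$, so again $s$ is not a stop color. If $s$ has value $\pm$, then the common page lies over $X_s^\pm$. By the construction of $X'$, this means that $e_{j-1}$ and $e_j$ are $(\pm)$--matched at $v_j$.

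Thus $e_0,v_1,e_1,\dots,v_\ell,e_\ell$ is a route obeying a subcritical rule, which contradicts the choice of $\sG$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main} and Corollary~\ref{cor:Teich}]
The circle, with a single mark, is a marked ramified $1$--torus with hyperbolic fundamental group. By Proposition~\ref{prop:Raise} and induction, for each $p\ge2$ there is a marked ramified $p$--torus $X$ with hyperbolic fundamental group. It is a nonpositively curved cube complex. By Proposition~\ref{prop:Fiber} it is a smooth manifold, which fibers over the circle when $p$ is odd. Proposition~\ref{prop:Bending} and Theorem~\ref{thm:BK}(\ref{item:Criterion}) provide the representation $\rho$.

Finally, $X$ is aspherical and $\pi_1X$ is torsion-free. So Theorem~\ref{thm:BK}(\ref{item:Closed}) shows that every representation in the component of $\rho$ is faithful and $\Hyp^{p,q}$--convex cocompact.
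\end{proof}

\end{document}
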